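\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}{Corollary}
\renewcommand{\themaincorollary}{\Alph{maincorollary}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\XX}{\mathfrak{X}}
\newcommand{\Z}{\mathcal{Z}_{\mathrm{Diff}}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Symmetries of $C^r$-generic vector fields]{Orbit equivalences and the diffeomorphism centralizer of $C^r$-generic vector fields}
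\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed connected manifold of dimension at least three and let $r\geq1$ be an integer. We prove that if a $C^r$-generic vector field on $M$ has a singularity or a periodic orbit, then every $C^{r-1,1}$ orbit equivalence of its flow with itself only slides points along their own orbits, and every $C^r$ time change of the flow has trivial $C^r$-diffeomorphism centralizer. The assumption on closed orbits is not needed when $r=1$, where the theorem covers all bi-Lipschitz orbit equivalences, or when $M$ has non-zero Euler characteristic. In all cases the generic centralizer lies in the closure of the flow. This extends a theorem of Obata on $C^1$-generic vector fields with finitely many sinks and sources.
\end{abstract}

\maketitle

\section{Introduction}

A typical dynamical system is expected to have no symmetries besides the obvious ones. For a diffeomorphism the obvious symmetries are its iterates, and Smale \cite{Smale} asked whether a $C^r$-generic diffeomorphism commutes with no other $C^r$-diffeomorphism. Bonatti, Crovisier and Wilkinson \cite{BCW} showed that this is so for $r=1$.

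Throughout the paper $M$ is a closed connected smooth Riemannian manifold of dimension $d$, and $r\geq 1$ is an integer. We write $\XX^r(M)$ for the space of $C^r$ vector fields, $X_t$ for the flow of $X$, and $M_X$ for the set where $X\neq0$.

One way to transfer Smale's question to flows is to consider the vector fields that commute with $X$; see Sad \cite{Sad} and Leguil--Obata--Santiago \cite{LOS}. This does not detect discrete symmetries, which are recorded by the \emph{$C^r$-diffeomorphism centralizer}
\[
\Z^r(X)=\{f\in\mathrm{Diff}^r(M): f\circ X_t=X_t\circ f\text{ for all }t\in\R\}.
\]
This group is \emph{trivial} if it equals $\{X_t:t\in\R\}$. It is \emph{quasi-trivial} if each of its elements has the form $x\mapsto X_{\tau(x)}(x)$ with $\tau:M\to\R$ continuous.

\begin{question}\label{q.main}
Is $\Z^r(X)$ trivial for a $C^r$-generic vector field $X$?
\end{question}

Obata \cite[Theorem A]{Obata} proved that $\Z^1(X)$ is quasi-trivial for a $C^1$-generic $X$ with finitely many sinks and sources, and trivial if moreover $X$ has at most countably many chain-recurrence classes. This answers the question for $r=1$ on surfaces. Bakker, Fisher and Hasselblatt \cite{BFH} obtained a trivial $C^\infty$-centralizer for $C^\infty$-generic Axiom A flows without cycles, other than transitive Anosov flows.

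We work in every finite regularity, and with a much larger group of symmetries. An \emph{orbit equivalence} of $X$ is a homeomorphism of $M$ that maps each orbit onto an orbit and preserves the direction of time. It need not commute with the flow. Let $\E^r(X)$ be the group of orbit equivalences $f$ such that $f$ and $f^{-1}$ are of class $C^{r-1,1}$, that is, $C^{r-1}$ with Lipschitz derivatives of order $r-1$. For $r=1$ this means that $f$ is bi-Lipschitz. We call $f$ \emph{inner} if there is a bounded continuous function $\tau:M_X\to\R$ such that
\[
f(x)=X_{\tau(x)}(x)\qquad\text{for all }x\in M_X .
\]
Smooth maps of this form were studied by Maksymenko \cite{Mak}. For a rigidity result on $C^1$ orbit equivalences of transitive Anosov flows in dimension three, see \cite[Section 10]{BFP}.

\begin{maintheorem}\label{thm.A}
Let $d\geq3$ and $1\leq r<\infty$. There is a residual set $\cR\subset\XX^r(M)$ such that every $X\in\cR$ with at least one singularity or periodic orbit has the following properties.
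\begin{enumerate}
\item Every $f\in\E^r(X)$ is inner. If $f$ is $C^1$, the function $\tau$ extends continuously to $M$.
\item For every positive $C^r$ function $a$ on $M$, the centralizer $\Z^r(aX)$ is trivial. In particular $\Z^r(X)$ is trivial.
\end{enumerate}
\end{maintheorem}

The next theorem covers vector fields with no closed orbit as well. Say that $X$ is \emph{rigid} if it has neither singularities nor periodic orbits, and there are continuous functions $\theta_k:M\to[k,\infty)$, $k\geq1$, such that the maps $x\mapsto X_{\theta_k(x)}(x)$ converge uniformly to the identity. A single non-recurrent point prevents this.

\begin{maintheorem}\label{thm.B}
Let $d\geq3$ and $1\leq r<\infty$. The set $\cR$ can be chosen so that every $X\in\cR$ which is not rigid has properties (1) and (2). Moreover, for every $X\in\cR$, each element of $\Z^r(X)$ is a uniform limit of maps $X_t$. In particular $\Z^r(X)$ is abelian.
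\end{maintheorem}

A $C^1$-generic vector field has a closed orbit by Pugh's general density theorem \cite{Pugh}. Thus both dynamical hypotheses of Obata's theorem can be dropped, and its first conclusion needs neither commutation with the flow nor, away from the singularities, differentiability.

\begin{maincorollary}\label{cor.A}
Let $d\geq3$. For a $C^1$-generic vector field, every bi-Lipschitz orbit equivalence is inner, and every $C^1$ time change has trivial $C^1$-diffeomorphism centralizer.
\end{maincorollary}

For $r\geq2$, rigidity can be excluded by the topology of $M$.

\begin{maincorollary}\label{cor.B}
Let $d\geq3$ and suppose that $M$ does not carry two everywhere independent continuous vector fields, as happens when $\chi(M)\neq0$ or $M=S^{4k+1}$. Then, for every finite $r$, a $C^r$-generic vector field on $M$ has properties (1) and (2).
\end{maincorollary}

We do not answer Question \ref{q.main} completely. For $r\geq2$ we do not know whether rigid vector fields can form a non-meagre set, and our method says nothing about $r=\infty$.

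The theorems rest on the following approximation result.

\begin{proposition}\label{prop.approx}
Let $d\geq3$. For a $C^r$-generic $X$, every $f\in\E^r(X)$ is the uniform limit of inner orbit equivalences $g_n$ such that $g_n$ and $g_n^{-1}$ are bounded in $C^{r-1,1}$. If $f$ commutes with the flow, the $g_n$ can be taken to commute with it too.
\end{proposition}

To pass from (1) to (2) we must exclude first integrals. This is a form of Thom's conjecture, discussed in \cite{LOS,Obata}. For first integrals of class $C^d$ the classical argument uses Sard's theorem (see \cite{Hurley,LOS}). We need the following version.

\begin{proposition}\label{prop.integrals}
Let $d\geq3$. For a $C^r$-generic $X$, every $X$-invariant function that is both $C^1$ and $C^{r-1,1}$ is constant.
\end{proposition}

Three ideas in the proofs come from earlier work. Distinguishing orbits by the distortion of the Jacobian goes back to Togawa \cite{Togawa} and \cite{BCW}, and was adapted to flows in \cite{LOS}. Semicontinuity on compact sets of bi-Lipschitz maps is used in \cite{BCW}. Bounding $\tau$ by means of the linear Poincar\'e flow is taken from \cite{Obata}.

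We do not use the unbounded distortion and large derivative properties of those papers. Instead we \emph{mark} a piece of orbit with a wave of wavelength about $s$ and amplitude about $s^r$. A symmetry with bounded $C^{r-1,1}$ norm cannot carry the marked piece to an unmarked one. We then mark many orbits and let $s\to0$.

Section \ref{sec.prelim} contains notation and generic properties. Propositions \ref{prop.approx} and \ref{prop.integrals} are proved in Sections \ref{sec.approx} and \ref{sec.integrals}, and the theorems in Section \ref{sec.thms}. Section \ref{sec.remarks} shows that in Corollary \ref{cor.A} Lipschitz cannot be weakened to H\"older, and that $d\geq3$ is needed.

\section{Preliminaries}\label{sec.prelim}

Until Section \ref{sec.remarks} we assume $d\geq3$.

\subsection{General notions on vector fields}

We use the norms $\|Y\|_k=\max_{j\leq k}\sup_M|\nabla^jY|$. For an interval $I$ we put $Y_I(y)=\{Y_t(y):t\in I\}$. Points of $M_Y$ are called \emph{regular}. At a regular point we identify $N(y)=Y(y)^\perp$ with $T_yM/\R Y(y)$. The \emph{linear Poincar\'e flow} $P_t(y):N(y)\to N(Y_t(y))$ is the map induced by $DY_t(y)$. By Liouville's formula,
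\begin{equation}\label{eq.liouville}
J_t(y):=\log|\det P_t(y)|=\int_0^t\dv Y(Y_{t'}(y))\,dt'-\log\frac{|Y(Y_t(y))|}{|Y(y)|}.
\end{equation}

A \emph{normal covector} at a regular point $y$ is a non-zero $\xi\in T_y^*M$ with $\xi(Y(y))=0$. Its image under the flow is the normal covector $\xi_t=\xi\circ DY_t(y)^{-1}$ at $Y_t(y)$. On the normal bundle, $\xi_t=\xi\circ P_t(y)^{-1}$.

\begin{lemma}\label{lem.connected}
If $U\subset M$ is open and connected and $S$ is a countable union of orbits, then $U\setminus S$ is connected and dense in $U$.
\end{lemma}

\begin{proof}
The set $S$ has measure zero, which gives density. Let $p,q\notin S$ lie in a coordinate ball. The points $m$ such that $[p,m]\cup[m,q]$ meets $S$ lie in countably many cones over $C^1$ curves. These have measure zero because $d\geq3$. Hence the ball minus $S$ is path connected, and the lemma follows by chaining balls.
\end{proof}

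\subsection{Orbit equivalences with bounded norm}

Fix a finite atlas with which to measure $C^{r-1,1}$ norms. For an integer $L\geq2$, let $\D_L$ be the set of $L$-bi-Lipschitz homeomorphisms $g$ of $M$ such that $g$ and $g^{-1}$ have $C^{r-1,1}$ norm at most $L$. It is compact for the uniform distance $d_0$. We write $C_L$ for positive constants that depend only on $L$, $r$ and $M$. For $Y\in\XX^1(M)$ put
\begin{align*}
\E_L(Y)&=\{g\in\D_L: g(Y_t(y))\in Y_{[t/L,Lt]}(g(y))\text{ for all }y\in M,\ t\geq0\},\\
\mathcal Z_L(Y)&=\{g\in\D_L: g\circ Y_t=Y_t\circ g\text{ for all }t\}\subset\E_L(Y).
\end{align*}

\begin{lemma}\label{lem.compact}
(a) Let $Y^n,Y\in\XX^1(M)$ with $\|Y^n-Y\|_0\to0$, and let $g_n\in\E_L(Y^n)$. Then a subsequence of $(g_n)$ converges to an element of $\E_L(Y)$. The same holds for $\mathcal Z_L$.

(b) If the singularities of $X$ are hyperbolic, every $f\in\E^r(X)$ belongs to some $\E_L(X)$.
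\end{lemma}

\begin{proof}
(a) The set $\D_L$ is compact, and by Gronwall's inequality $Y^n_t\to Y_t$ uniformly for bounded $t$.

(b) The map $f$ is bi-Lipschitz and permutes the singularities, and $|X|$ is comparable to the distance to the singular set (or to $1$, if that set is empty). So $|X\circ f|$ is comparable to $|X|$. An orbit meets a flow box in countably many plaques. Hence, for $y$ regular, $f(X_t(y))=X_{\alpha(t)}(f(y))$ with $\alpha$ continuous and increasing, and $\alpha(0)=0$. Comparing lengths of orbit arcs shows that $\alpha$ is bi-Lipschitz with a constant independent of $y$.
\end{proof}

Let $g\in\E_L(Y)$. Letting $t\to0$ in the definition gives
\begin{equation}\label{eq.speed}
L^{-2}|Y(y)|\leq|Y(g(y))|\leq L^2|Y(y)|,
\end{equation}
so $g$ preserves $M_Y$. There is a locally Lipschitz function $\alpha:\R\times M_Y\to\R$ with
\begin{equation}\label{eq.alpha}
g(Y_t(y))=Y_{\alpha(t,y)}(g(y)),\qquad L^{-1}\leq\alpha(t,y)/t\leq L\quad(t\neq0).
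\end{equation}
For small $t$ it is read in a flow box at $g(y)$, and it is extended to all $t$ by additivity along orbits.

At almost every $y\in M_Y$ the derivative $Dg(y)$ exists and maps $\R Y(y)$ to $\R Y(g(y))$. It induces a map $N_g(y):N(y)\to N(g(y))$ with $\|N_g(y)^{\pm1}\|\leq L$. With $e=Y/|Y|$, put
\begin{equation}\label{eq.u}
u_g(y)=\log|\det N_g(y)|=\log|\det Dg(y)|-\log|Dg(y)e(y)|.
\end{equation}
Differentiate \eqref{eq.alpha} in $y$ and pass to the normal bundle, where the term containing the derivative of $\alpha$ disappears. Taking determinants, we get for each $t$ and almost every regular $y$
\begin{equation}\label{eq.cocycle}
J_t(y)-J_{\alpha(t,y)}(g(y))=u_g(y)-u_g(Y_t(y)).
\end{equation}
If $r\geq2$, this holds at every regular point.

\subsection{$C^r$-generic properties}

Let $\cR_1\subset\XX^r(M)$ be the set of $X$ such that all singularities and periodic orbits are hyperbolic, and $DX(\sigma)$ has simple eigenvalues and non-zero trace at each singularity $\sigma$. When $r=1$ we also require that $X$ have a singularity or a periodic orbit. This set is residual by the Kupka--Smale theorem \cite{PdM} and by Pugh's theorem \cite{Pugh} that, $C^1$-generically, closed orbits are dense in the non-wandering set. A field in $\cR_1$ has finitely many singularities and countably many periodic orbits.

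\begin{lemma}\label{lem.persist}
There is a residual set $\cR_2\subset\XX^r(M)$ with the following property. For $X\in\cR_2$, $f\in\E_L(X)$ and $\varepsilon>0$, there is $\eta>0$ such that every $Y$ with $\|Y-X\|_r<2\eta$ has some $g\in\E_L(Y)$ with $d_0(f,g)<\varepsilon$. The same holds for $\mathcal Z_L$.
\end{lemma}

\begin{proof}
Let $B$ be the closure of a set in a countable base of $\D_L$. By Lemma \ref{lem.compact}(a), the set $\{Y:\E_L(Y)\cap B\neq\emptyset\}$ is closed, so its boundary is nowhere dense. Remove these boundaries for all $L$ and $B$, and do the same for $\mathcal Z_L$. Given $f$, choose $B\ni f$ of diameter less than $\varepsilon$.
\end{proof}

\section{Proof of Proposition \ref{prop.approx}}\label{sec.approx}

\subsection{Finite differences}\label{ss.diff}

Let $Y$ be a $C^\infty$ vector field, $x$ a regular point, $\xi$ a normal covector at $x$, and $t_0,t_1\in\R$. Define a flow box chart $\Theta$ near $0\in T_xM$, and a function $\varphi$, by
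\[
\Theta(tY(x)+n)=Y_t(\exp_xn)\quad(n\in N(x)),\qquad\varphi=\xi\circ\Theta^{-1}.
\]
Then $D\Theta(0)=\mathrm{Id}$. The function $\varphi$ is constant on the plaques of the box, and $d\varphi=\xi_t$ at the point $Y_t(x)$ of the central plaque. Choose $v_0,v_1\in T_xM$ with
\[
\xi(v_m)=\pi,\qquad|DY_{t_m}(x)v_m|=\pi/|\xi_{t_m}|\qquad(m=0,1).
\]
For $k\geq1$ and small $s>0$ put
\[
y_{ij}=\Theta(siv_0+sjv_1),\qquad
\Lambda_kh=4^{-k}\sum_{i,j=0}^k(-1)^{i+j}\binom ki\binom kj h(y_{ij}).
\]
Note that $\varphi(y_{ij})=\pi s(i+j)$. The operator $\Lambda_k$ detects a wave in $\varphi$, since $\Lambda_k\cos(\varphi/s)=1$. On the other hand it is small on functions that are regular at either of the times $t_0,t_1$.

\begin{lemma}\label{lem.diff}
Let $k\geq1$ and let $s\to0$.

(a) If the functions $h_s$ are bounded in $C^{k-1,1}$ near $x$, then $\Lambda_kh_s=O(s^k)$.

(b) Let $m\in\{0,1\}$. In the exponential chart at $Y_{t_m}(x)$, suppose that $u_s=F(p_s,q_s)$, where the maps $p_s$ are bounded in $C^{k,1}$ and the maps $q_s$ have $C^{k-1,1}$ norm at most $C$. Suppose that $F$ is smooth, with $\|\partial_qF\|\leq C$, near a compact set containing the values of all $(p_s,q_s)$. Then
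\[
|\Lambda_{k+1}(u_s\circ Y_{t_m})|\leq s^k\big(C'|\xi_{t_m}|^{-k}+o(1)\big),
\]
where $C'$ depends only on $C$, $k$ and the dimensions.
\end{lemma}

\begin{proof}
For fixed $j$, the sum over $i$ is, up to a constant factor, a finite difference of step $s$ along a smooth curve. This gives (a).

For (b) take $m=0$; the other case is symmetric. By mollification we may assume that $p_s$ and $q_s$ are smooth, with the same bounds. Fix $j$ and put $c(t)=Y_{t_0}(\Theta(tv_0+sjv_1))$ for $0\leq t\leq(k+1)s$. Then $|c'|=\pi/|\xi_{t_0}|+O(s)$. By the chain rule,
\[
(u_s\circ c)^{(k)}=\partial_qF\cdot D^kq_s(c',\dots,c')+R .
\]
Here $R$ is a smooth function of the derivatives of $c$, those of $p_s$ up to order $k$, and those of $q_s$ up to order $k-1$. So $R$ is Lipschitz uniformly in $s$, and its oscillation is $O(s)$. Finally, the $(k+1)$-th difference of step $s$ of a function is bounded by $s^k$ times the oscillation of its $k$-th derivative.
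\end{proof}

\subsection{Marking a piece of orbit}

\begin{definition}
Let $x\in M_Y$ and $K,\ell>0$. The pair $(x,\ell)$ is a \emph{$K$-window} for $Y$ if there is a normal covector $\xi$ at $x$ such that $w(t)=|\xi_t|^{1-r}$ satisfies
\[
\int_0^\ell w(t)\,dt>K\big(w(0)+w(\ell)\big).
\]
\end{definition}

This condition is open in $x$, $\ell$ and $Y\in\XX^1(M)$. For $r=1$ it says only that $\ell>2K$.

\begin{lemma}\label{lem.mark}
For all $L$ and $\eta>0$ there is $K=K(L,\eta)$ with the following property. Let $Y$ be $C^\infty$ and let $(x,\ell)$ be a $K$-window such that $t\mapsto Y_t(x)$ is injective on $[0,\ell]$. Let $V$ and $O$ be open neighbourhoods of $Y_{[0,\ell]}(x)$ and $Y_{[-L\ell,\ell]}(x)$ respectively. Then for all small $s>0$ there is a $C^\infty$ vector field $Y^s$ such that:
\begin{itemize}
\item $Y^s-Y$ is supported in $V$ and $\|Y^s-Y\|_r<\eta$;
\item $\|Y^s-Y\|_0\to0$ as $s\to0$;
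\item $g(x)\in O$ for every $g\in\E_L(Y^s)$.
\end{itemize}
\end{lemma}

\begin{proof}
The value of $K$ is fixed at the end. The compact set $Y_{[0,L\ell]}(M\setminus O)$ is disjoint from $Y_{[0,\ell]}(x)$. Shrink $V$ so that it is also disjoint from $\overline V$.

We use the notation of \S\ref{ss.diff}, with the covector $\xi$ of the window, $t_0=0$ and $t_1=\ell$. The chart $\Theta$ extends to a thin flow box in $V$ around the whole arc $Y_{[0,\ell]}(x)$. Choose a smooth function $\rho:M\to[0,1]$, compactly supported in the part $0<t<\ell$ of this box, such that
\begin{equation}\label{eq.I}
I:=\int_0^\ell\rho(Y_t(x))w(t)\,dt>K\big(w(0)+w(\ell)\big).
\end{equation}
Define
\[
Y^s=Y+\frac\eta2\,s^r\sin(\varphi/s)\,\rho\,\frac{\nabla\varphi}{|\nabla\varphi|^{r+1}}.
\]
Among the derivatives of $Y^s-Y$ of order at most $r$, every term is $O(s)$ except the one in which the sine is differentiated $r$ times. That term has norm at most $\eta/2$. This gives the first two properties.

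Suppose that the third fails along a sequence $s=s_n\to0$, and take $g_n\in\E_L(Y^s)$ with $g_n(x)\notin O$. We may assume that $g_n\to g\in\E_L(Y)$. The point $z=g(x)$ is regular and $z\notin O$. Let $J$ and $J^s$ be the functions \eqref{eq.liouville} for $Y$ and $Y^s$, and let $\alpha_n$ be given by \eqref{eq.alpha} for $g_n$ and $Y^s$. We estimate $\Lambda_r\Delta_n$ in two ways, where
\[
\Delta_n(y)=J^s_\ell(y)-J^s_{\alpha_n(\ell,y)}(g_n(y)).
\]

\emph{The marked piece.} The function $\sin(\varphi/s)$ vanishes on the arc $Y_{[0,\ell]}(y_{ij})$. Therefore $Y^s_t(y_{ij})=Y_t(y_{ij})$ for $0\leq t\leq\ell$, and on this arc
\[
\dv Y^s=\dv Y+(-1)^{i+j}\frac\eta2\,s^{r-1}\rho\,|\nabla\varphi|^{1-r}.
\]
By \eqref{eq.liouville}, $J^s_\ell(y_{ij})=J_\ell(y_{ij})+(-1)^{i+j}s^{r-1}(\eta I/2+o(1))$. Since $J_\ell$ is smooth, Lemma \ref{lem.diff}(a) gives $\Lambda_rJ^s_\ell=s^{r-1}(\eta I/2+o(1))$.

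\emph{Its image.} By the choice of $V$, we have $Y^s=Y$ on a fixed neighbourhood of $Y_{[0,L\ell]}(z)$. Let $B_n$ be a ball around $x$, of radius $O(s)$, containing the points $y_{ij}$. By \eqref{eq.alpha}, the intervals $\alpha_n(\ell,B_n)$ approach the finite set of $t\in[0,L\ell]$ such that $Y_t(z)=g(Y_\ell(x))$. Along a subsequence they converge to one point $t_*$.

Let $\theta$ be a smooth function near $Y_{t_*}(z)$ with $d\theta(Y)=1$, and put
\[
A_n(y)=t_*+\theta\big(g_n(Y_\ell(y))\big)-\theta\big(Y_{t_*}(g_n(y))\big).
\]
For large $n$ we have $\alpha_n(\ell,y_{ij})=A_n(y_{ij})$. So at the points $y_{ij}$ the second term of $\Delta_n$ equals $J_{A_n(y)}(g_n(y))$. These functions of $y$ are bounded in $C^{r-1,1}$ near $x$, so by Lemma \ref{lem.diff}(a) they contribute $O(s^r)$. Hence
\begin{equation}\label{eq.lower}
\Lambda_r\Delta_n=s^{r-1}\big(\eta I/2+o(1)\big).
\end{equation}

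\emph{The two ends.} We claim that
\begin{equation}\label{eq.upper}
|\Lambda_r\Delta_n|\leq s^{r-1}\big(C_L(w(0)+w(\ell))+o(1)\big).
\end{equation}
If $r=1$, then \eqref{eq.cocycle} gives $|\Delta_n|\leq2(d-1)\log L$ almost everywhere, and hence at all regular points by continuity. This proves the claim, as $w\equiv1$.

If $r\geq2$, then \eqref{eq.cocycle} gives $\Lambda_r\Delta_n=\Lambda_ru_{g_n}-\Lambda_r(u_{g_n}\circ Y_\ell)$. Near $x$ and near $Y_\ell(x)$ we have $Y^s=Y$. Take exponential charts at either of these points and at its image under $g$. By \eqref{eq.u}, $u_{g_n}=F(p,q)$ with $p(y)=(y,g_n(y))$ and $q=Dg_n$. The smooth function $F$ does not depend on $n$, and $\|\partial_qF\|\leq C_L$ because $g_n$ is $L$-bi-Lipschitz and $|e|=1$. Lemma \ref{lem.diff}(b) with $k=r-1$ now gives \eqref{eq.upper}.

The constant in \eqref{eq.upper} does not depend on $Y$, $x$ or $\ell$. With $K=2C_L/\eta$, the relations \eqref{eq.I}, \eqref{eq.lower} and \eqref{eq.upper} are incompatible.
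\end{proof}

\subsection{Orbits without windows}

Let $X\in\cR_1$. A \emph{separatrix} is a regular orbit contained in a one-dimensional stable or unstable manifold of a singularity. Let $S$ be the union of the singularities, the periodic orbits and the separatrices. It is a countable union of orbits.

\begin{lemma}\label{lem.windows}
Let $X\in\cR_1$, $K>0$ and $x\in M_X$. If no $K$-window starts on the orbit of $x$, then this orbit is a periodic sink, a periodic source or a separatrix.
\end{lemma}

\begin{proof}
The hypothesis forces $r\geq2$. For every normal covector $\xi$ at $x$ it gives
\begin{equation}\label{eq.nowindow}
\int_a^bw\leq K\big(w(a)+w(b)\big)\qquad\text{for all }a<b.
\end{equation}
The function $W(t)=\int_{-t}^tw$ satisfies $W\leq KW'$, so $\int_\R w=\infty$. By \eqref{eq.nowindow}, $w$ must then tend to infinity in at least one direction of time. Thus each $\xi_t$ tends to $0$ as $t\to+\infty$ or as $t\to-\infty$. A vector space is not the union of two proper subspaces, so one direction works for all $\xi$. Reversing time if necessary, we assume that it is $t\to+\infty$.

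There is then $T\geq1$ such that $w(t)\geq w(0)$ for all $t\geq T$ and all $\xi$. For $t\geq T$ the function $W_+(t)=\int_0^tw$ satisfies $W_+\leq2Kw=2KW_+'$. Also $W_+(t)\geq c\,w(t)$ for a constant $c>0$, because $\log w$ is uniformly Lipschitz. Hence for $t\geq T$ and $h\geq0$,
\[
2Kw(t+h)\geq W_+(t+h)\geq e^{h/2K}W_+(t)\geq c\,e^{h/2K}w(t).
\]
As this holds for every $\xi$, there are $C,\lambda>0$ such that
\begin{equation}\label{eq.expand}
\|P_h(y)^{-1}\|\leq Ce^{-\lambda h}\qquad(h\geq0)
\end{equation}
for $y\in X_{[T,\infty)}(x)$. By continuity it also holds at the regular points of $\omega(x)$. There are three cases.

\emph{The set $\omega(x)$ contains no singularity.} By \eqref{eq.expand} and uniform continuity, the backward Poincar\'e maps along orbits in $\omega(x)$ contract normal discs of a uniform radius exponentially. Take a backward recurrent point $y\in\omega(x)$. A long and close backward return maps the disc at $y$ into itself as a contraction. So the backward orbit of $y$ converges to a periodic source $\gamma$. Then $\gamma\subset\omega(x)$, which for a source implies $x\in\gamma$.

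\emph{The set $\omega(x)$ is a singularity $\sigma$.} Vectors in $T_xW^s(\sigma)$ tend to $0$ in forward time. By \eqref{eq.expand} they are collinear with $X(x)$. So $\dim W^s(\sigma)=1$.

\emph{The set $\omega(x)$ strictly contains a singularity $\sigma$.} Then $\sigma$ is a saddle and $\omega(x)$ contains a regular point $y\in W^u(\sigma)$. By \eqref{eq.expand}, $P_{-h}(y)\to0$ as $h\to\infty$. The map induced by $DX_{-h}(y)$ on $T_yM/T_yW^u(\sigma)\neq0$ is a quotient of $P_{-h}(y)$. But this map expands exponentially, as it does at $\sigma$. So this case does not occur.
\end{proof}

\subsection{Singularities, sinks and sources}

\begin{lemma}\label{lem.bound}
Let $X\in\cR_1$ and $g\in\E_L(X)$. Suppose that $g(x)=X_{\tau(x)}(x)$ on $M\setminus S$, where $\tau:M\setminus S\to\R$ is continuous.

(a) For every $x\notin S$ we have $\|P_{\tau(x)}(x)^{\pm1}\|\leq L$.

(b) Let $\gamma$ be a singularity, a periodic sink or a periodic source. There are a neighbourhood $U$ of $\gamma$ and $T>0$, depending only on $X$, $L$ and $\gamma$, such that $|\tau|<T$ on $U\setminus S$.
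\end{lemma}

\begin{proof}
(a) Let $\theta$ be a $C^r$ function near $g(x)$ with $d\theta(X)=1$. For $y\notin S$ close to $x$,
\begin{equation}\label{eq.localtau}
\tau(y)=\tau(x)+\theta(g(y))-\theta(X_{\tau(x)}(y)).
\end{equation}
So $\tau$ extends to a Lipschitz function near $x$, and $g(y)=X_{\tau(y)}(y)$ there by density. Differentiating, we get $N_g(y)=P_{\tau(y)}(y)$ almost everywhere. The bound follows by continuity.

(b) Put $C=(d+1)\log L$. By (a), \eqref{eq.liouville} and \eqref{eq.speed},
\begin{equation}\label{eq.divbound}
\Big|\int_0^{\tau(y)}\dv X(X_t(y))\,dt\Big|\leq C\qquad(y\notin S).
\end{equation}
Since $d\geq3$, one of $W^s(\gamma)$ and $W^u(\gamma)$ has dimension at least two, so it contains a point $x\notin S$. Say $x\in W^s(\gamma)$; the other case is symmetric. The mean of $\dv X$ on $\gamma$ is not zero. Hence there is $T$ such that
\begin{equation}\label{eq.divgrow}
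\Big|\int_a^b\dv X(X_t(x))\,dt\Big|\geq C+1\qquad\text{if }a,b\geq0\text{ and }|a-b|\geq T.
\end{equation}
Passing to the limit, the integrals of $\dv X$ over the times from $0$ to $\pm T$ have modulus at least $C+1$ at the points of $\gamma$. They have modulus greater than $C$ on a connected open neighbourhood $U$ of $\gamma$. By \eqref{eq.divbound}, $\tau$ omits the values $\pm T$ on the connected set $U\setminus S$.

By \eqref{eq.alpha}, for every $y\notin S$,
\begin{equation}\label{eq.transport}
t+\tau(X_t(y))=\tau(y)+\alpha(t,y).
\end{equation}
So for large $t$ we have $X_t(x)\in U$ and $t+\tau(X_t(x))\geq0$. Then \eqref{eq.divbound} and \eqref{eq.divgrow} give $|\tau(X_t(x))|<T$. Therefore $|\tau|<T$ on all of $U\setminus S$.
\end{proof}

\subsection{End of the proof}

By Lemma \ref{lem.compact}(b), the next statement implies Proposition \ref{prop.approx}.

\begin{lemma}\label{lem.dense}
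Let $X\in\cR_1\cap\cR_2$. For every $L$, the inner elements of $\E_L(X)$ are dense in $\E_L(X)$, and the inner elements of $\mathcal Z_L(X)$ are dense in $\mathcal Z_L(X)$.
\end{lemma}

\begin{proof}
We treat $\E_L$; the proof for $\mathcal Z_L$ is the same. Fix $f\in\E_L(X)$ and $\varepsilon>0$. Take $\eta$ from Lemma \ref{lem.persist} and $K=K(L,\eta)$ from Lemma \ref{lem.mark}. For rational $\ell>0$, let $U_\ell$ be the open set of $x$ such that $(x,\ell)$ is a $K$-window for $X$. Choose a sequence of pairs $(x_i,\ell_i)$, with the points $x_i\in U_{\ell_i}\setminus S$ on pairwise distinct orbits, such that $\{x_i:\ell_i=\ell\}$ is dense in $U_\ell$ for each $\ell$.

Fix $m\geq1$. For $i\leq m$, let $O_i$ be the open $1/m$-neighbourhood of $X_{[-L\ell_i,\ell_i]}(x_i)$. Choose a $C^\infty$ field $Y$ with $\|Y-X\|_r<\min(\eta,1/m)$. If $Y$ is close enough to $X$, then for $i\leq m$ the pairs $(x_i,\ell_i)$ are $K$-windows for $Y$, and the arcs $Y_{[-L\ell_i,\ell_i]}(x_i)$ are embedded, pairwise disjoint and contained in the respective $O_i$. Take pairwise disjoint neighbourhoods $V_i$ of these arcs.

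Apply Lemma \ref{lem.mark} successively in $V_1,\dots,V_m$. By Lemma \ref{lem.compact}(a), the property that all elements of $\E_L$ send $x_j$ into $O_j$ survives $C^0$-small changes of the vector field. So if $s$ is small enough at each step, the conclusions of the earlier steps are kept. The supports are disjoint, so we obtain a field $Y^{(m)}$ with
\[
\|Y^{(m)}-X\|_r<2\eta,\qquad\|Y^{(m)}-X\|_0<2/m,
\]
such that every element of $\E_L(Y^{(m)})$ sends $x_i$ into $O_i$ for all $i\leq m$.

By Lemma \ref{lem.persist} there is $g_m\in\E_L(Y^{(m)})$ with $d_0(f,g_m)<\varepsilon$. Let $g\in\E_L(X)$ be a limit point of $(g_m)$. Then $d_0(f,g)\leq\varepsilon$, and $g(x_i)\in X_{[-L\ell_i,\ell_i]}(x_i)$ for all $i$. By density,
\begin{equation}\label{eq.window}
g(x)\in X_{[-L\ell,\ell]}(x)\qquad\text{for all }x\in U_\ell .
\end{equation}

It remains to show that $g$ is inner. By Lemma \ref{lem.windows}, every orbit outside $S$ meets some $U_\ell$. So for $x\notin S$ there is a unique $\tau(x)$ with $g(x)=X_{\tau(x)}(x)$, and \eqref{eq.transport} holds. Let $G$ be the set of points having a neighbourhood $U$ such that $\tau$ is bounded on $U\setminus S$. It is invariant by \eqref{eq.transport}, and it contains each $U_\ell$ by \eqref{eq.window}. By Lemma \ref{lem.windows}, its complement consists only of singularities, separatrices, and periodic sinks and sources.

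At a regular point $p\in G$, the limit values of $\tau$ lie in the discrete set $\{t:X_t(p)=g(p)\}$. If $p\notin S$ this set is a single point, so $\tau$ is continuous on $M\setminus S$. Lemma \ref{lem.bound}(b) now shows that $G$ contains the singularities and the periodic sinks and sources. Being open and invariant, it also contains the separatrices. Thus $G=M$, and $\tau$ is bounded by compactness.

Finally, small balls with $S$ removed are connected. Hence $\tau$ has only one limit value at each regular point, and it extends continuously to $M_X$.
\end{proof}

\section{Proof of Proposition \ref{prop.integrals}}\label{sec.integrals}

Let $U$ range over the non-empty sets of a countable base of $M$, let $W$ range over a countable $C^0$-dense set of $C^\infty$ vector fields, and let $L\geq2$ be an integer. Denote by $\mathcal K=\mathcal K(U,W,L)$ the set of functions $\psi:M\to[-L,L]$ with $C^{r-1,1}$ norm at most $L$ such that
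\[
d\psi(W)\geq1/L\quad\text{almost everywhere in }U.
\]
Every non-constant function that is $C^1$ and $C^{r-1,1}$ lies in one of these sets. Each $\mathcal K$ is compact in the uniform topology. So the set $\mathcal F$ of fields in $\XX^r(M)$ having an invariant function in $\mathcal K$ is closed. It suffices to show that $\mathcal F$ has empty interior.

Suppose not. Then there are a $C^\infty$ field $Y$ with hyperbolic singularities and $\eta>0$ such that $\mathcal F$ contains the open ball of radius $\eta$ around $Y$.

\begin{lemma}\label{lem.covector}
There are a regular point $x\in U$, recurrent in neither direction of time, and a normal covector $\xi$ at $x$ such that $\sup_{t<0}|\xi_t|=\sup_{t>0}|\xi_t|=\infty$.
\end{lemma}

\begin{proof}
Take a smooth function $\zeta\geq0$, supported in $U$ and not identically zero, with $\|\zeta W\|_r<\eta$. Let $\psi\in\mathcal K$ be invariant for $Y+\zeta W$. Then $d\psi(Y)\leq-\zeta/L$ almost everywhere. Integrating along orbits gives
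\begin{equation}\label{eq.occupation}
\int_\R\zeta(Y_t(y))\,dt\leq2L^2.
\end{equation}
Over a bounded time interval this holds for almost every $y$, and hence for every $y$ by continuity. So \eqref{eq.occupation} holds for all $y$. In particular, points with $\zeta>0$ are regular and recurrent in neither direction.

By \eqref{eq.liouville}, the change of variables $y=Y_t(x)$ gives $dy/|Y(y)|=e^{J_t(x)}dx/|Y(x)|$. Therefore
\[
\int_M\int_\R\zeta(x)e^{J_t(x)}\,dt\,\frac{dx}{|Y(x)|}
=\int_M\int_\R\zeta(Y_{-t}(y))\,dt\,\frac{dy}{|Y(y)|}
\leq2L^2\int_M\frac{dy}{|Y(y)|}.
\]
The last integral is finite, since the singularities are hyperbolic and $d\geq2$. So there is $x$ with $\zeta(x)>0$ and $\int_\R|\det P_t(x)|\,dt<\infty$. Then $\|P_t(x)^{-1}\|$ is unbounded both for $t>0$ and for $t<0$. The covectors in $N(x)^*$ with bounded forward orbit form a proper subspace, and so do those with bounded backward orbit. Take $\xi$ outside both.
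\end{proof}

We use the notation of \S\ref{ss.diff} for these $x$ and $\xi$. Take the flow box inside $U$, and so small that the orbit of $x$ meets its closure only along the central plaque. Choose a smooth $\rho\geq0$ supported in the box, with $\rho(x)>0$ and $\sup\rho\,|\nabla\varphi|^r|W|<\eta$. Put $c=\int_\R\rho(Y_t(x))\,dt>0$. For small $s$, the field
\[
Y+s^r\cos(\varphi/s)\,\rho\,W
\]
is within $\eta$ of $Y$, so it has an invariant function $\psi_s\in\mathcal K$. Almost everywhere,
\[
d\psi_s(Y)=-s^r\cos(\varphi/s)\,\rho\,d\psi_s(W).
\]

Fix $t_0<0<t_1$ of large modulus. For $y$ near $x$, the arc $Y_{[t_0,t_1]}(y)$ meets the support of $\rho$ only on the plaque of $y$, where $\varphi=\varphi(y)$. Integrating along this arc,
\[
\cos\frac{\varphi(y)}s\,\Big(\psi_s(Y_{t_0}(y))-\psi_s(Y_{t_1}(y))\Big)
\geq\frac{s^r}L\cos^2\frac{\varphi(y)}s\int_{t_0}^{t_1}\rho(Y_t(y))\,dt.
\]
This holds for almost every $y$ near $x$, and hence for all of them. Evaluating at the points $y_{ij}$ gives
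\[
\Lambda_{r+1}(\psi_s\circ Y_{t_0}-\psi_s\circ Y_{t_1})\geq s^r\big(c/L+o(1)\big).
\]
Lemma \ref{lem.diff}(b), with $k=r$ and $F(p,q)=q$, bounds the left side from above. Letting $s\to0$ we get
\[
c/L\leq C_L\big(|\xi_{t_0}|^{-r}+|\xi_{t_1}|^{-r}\big).
\]
By Lemma \ref{lem.covector} this fails for suitable $t_0$ and $t_1$. The contradiction proves Proposition \ref{prop.integrals}. \qed

\section{Proof of Theorems \ref{thm.A} and \ref{thm.B}}\label{sec.thms}

Let $\cR_3$ be the residual set of Proposition \ref{prop.integrals}, and put $\cR=\cR_1\cap\cR_2\cap\cR_3$. Fix $X\in\cR$.

\begin{lemma}\label{lem.inner}
If $X$ is not rigid, every $f\in\E^r(X)$ is inner.
\end{lemma}

\begin{proof}
Take $L$ with $f\in\E_L(X)$. By Lemma \ref{lem.dense} there are inner maps $g_n\in\E_L(X)$, with time functions $\tau_n$, converging to $f$.

Let $Q\subset M_X$ be compact, and let $b>0$ not be a multiple of the period of a periodic orbit; this excludes only countably many $b$. We claim that
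\begin{equation}\label{eq.omit}
\tau_n-\tau_m\ \text{ omits the values }\pm b\text{ on }Q\text{ for all large }n,m.
\end{equation}
Indeed, $X_{\tau_n(x)-\tau_m(x)}(g_m(x))=g_n(x)$, and $d_0(g_n,g_m)\to0$. By \eqref{eq.speed}, the sets $g_m(Q)$ lie in a fixed compact subset of $M_X$. On that set $\dist(X_{\pm b}(y),y)$ has a positive lower bound. This proves \eqref{eq.omit}.

Suppose first that $(\tau_n(p))$ has a convergent subsequence for some regular point $p$, and pass to it. Apply \eqref{eq.omit} to connected sets $Q\ni p$ and to arbitrarily small $b$. It shows that $(\tau_n)$ is uniformly Cauchy on $Q$. As $M_X$ is connected, $\tau_n$ converges locally uniformly to a continuous function $\tau$ on $M_X$, and $f(x)=X_{\tau(x)}(x)$. By Lemma \ref{lem.bound}(b), $\tau$ is bounded near the singularities. So $f$ is inner.

Suppose now that $|\tau_n(p)|\to\infty$ for every regular $p$. By Lemma \ref{lem.bound}(b), $X$ has no singularity. The bound in Lemma \ref{lem.bound}(a) extends to $M_X$ by continuity, and at a hyperbolic periodic point it would bound $\tau_n$. So $X$ has no periodic orbit either.

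Apply \eqref{eq.omit} with $Q=M$ and $b=k$. For $m$ large and $n$ much larger, $|\tau_n-\tau_m|>k$ at one point, and hence on all of $M$. Exchanging $n$ and $m$ if necessary, the function $\theta_k=(\tau_n-\tau_m)\circ g_m^{-1}$ is greater than $k$. The map $y\mapsto X_{\theta_k(y)}(y)$ is $g_n\circ g_m^{-1}$, which can be taken within $1/k$ of the identity. Thus $X$ is rigid, contrary to the hypothesis.
\end{proof}

\begin{lemma}\label{lem.sing}
If $f\in\E^r(X)$ is inner and $C^1$, its time function $\tau$ extends continuously to $M$.
\end{lemma}

\begin{proof}
Let $\sigma$ be a singularity, placed at the origin of a chart. As $\tau$ is bounded, $f(\sigma)=\sigma$. Put $A=DX(\sigma)$ and $B=Df(\sigma)$; both are invertible. If $x_n\to0$, $x_n/|x_n|\to v$ and $\tau(x_n)\to c$, then
\begin{equation}\label{eq.blowup}
Bv=e^{cA}v.
\end{equation}
Since $Df(x)X(x)$ is collinear with $X(f(x))$, the vectors $BAv$ and $ABv$ are collinear for every $v$. Hence $BAB^{-1}=\kappa A$ for a scalar $\kappa$, and $\kappa=1$ because $\operatorname{tr}A\neq0$.

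As $A$ has simple eigenvalues, it has a cyclic unit vector $v_0$. By \eqref{eq.blowup}, $Bv_0=e^{c_0A}v_0$ for some $c_0$. The matrix $B-e^{c_0A}$ commutes with $A$ and vanishes on $v_0$, so it is zero. Any limit value $c$ of $\tau$ at $\sigma$ therefore satisfies $e^{(c-c_0)A}v=v$ for some unit vector $v$. By hyperbolicity, $c=c_0$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm.A} and \ref{thm.B}]
Suppose that $X$ is not rigid, which is the case if it has a singularity or a periodic orbit. Lemmas \ref{lem.inner} and \ref{lem.sing} give property (1).

For (2), let $f\in\Z^r(aX)$. Then $f\in\E^r(X)$, so $f(x)=X_{\tau(x)}(x)$ with $\tau$ continuous on $M$. Equivalently,
\[
f(x)=(aX)_{\vartheta(x)}(x),\qquad\vartheta(x)=\int_0^{\tau(x)}\frac{dt}{a(X_t(x))}.
\]
Since $f$ commutes with the flow of $aX$, the continuous function $\vartheta$ is constant on each orbit outside $S$. By density it is invariant. It is $C^r$ on $M_X$, by formula \eqref{eq.localtau} applied to $aX$.

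If $\vartheta(M)$ were a non-trivial interval, we could choose a smooth $\beta:\R\to\R$ that is not constant on it but is constant near each of the finitely many values of $\vartheta$ at the singularities. Then $\beta\circ\vartheta$ would be a non-constant $X$-invariant $C^r$ function on $M$, contradicting $X\in\cR_3$. So $\vartheta$ is constant, which proves (2).

It remains to prove the second assertion of Theorem \ref{thm.B} when $X$ is rigid. In that case $M_X=M$, and $r\geq2$ by the definition of $\cR_1$. By Lemma \ref{lem.dense}, each $f\in\Z^r(X)$ is a uniform limit of inner elements of some $\mathcal Z_L(X)$. Their time functions are invariant. They are $C^{r-1,1}$ by \eqref{eq.localtau}, hence $C^1$, and so they are constant. Thus $f$ is a uniform limit of maps $X_t$, and it commutes with every element of $\Z^r(X)$.
\end{proof}

Corollary \ref{cor.A} is the case $r=1$ of Theorem \ref{thm.A}.

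\begin{proof}[Proof of Corollary \ref{cor.B}]
Suppose that $X$ is rigid. For $k$ large we can write, in a unique way,
\[
X_{\theta_k(y)}(y)=X_{t(y)}(\exp_yn(y)),
\]
with $t(y)$ and $n(y)\in N(y)$ small. Both depend continuously on $y$. If $n(y)=0$, then $y$ is periodic, which is excluded. So $X$ and $n$ are everywhere independent. Hence $M$ carries no rigid vector field, and Theorem \ref{thm.B} applies.
\end{proof}

\section{Remarks on the hypotheses}\label{sec.remarks}

Inner orbit equivalences are always plentiful: every smooth function $\tau$ that is small in the $C^1$ norm defines one. We end with two examples concerning the hypotheses of Corollary \ref{cor.A}.

\emph{Lipschitz cannot be replaced by $\nu$-H\"older, for any $\nu<1$.} Consider the non-empty $C^1$-open set of fields having a singular sink $\sigma_+$ and a singular source $\sigma_-$ whose basins intersect, with $\|DX(\sigma_\pm)\pm\mathrm{Id}\|<\delta$. In the intersection of the basins, take a small transverse disc $\Sigma$ that meets each orbit at most once. Let $h\neq\mathrm{id}$ be a diffeomorphism of $\Sigma$ supported in its interior. Put $f(X_t(y))=X_t(h(y))$ for $y\in\Sigma$ and $t\in\R$, and let $f$ be the identity elsewhere.

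Then $f$ is a homeomorphism that commutes with the flow, moves some orbits, and is $C^1$ away from $\sigma_\pm$. At $p=X_t(y)$ we have
\[
\|Df^{\pm1}(p)\|\leq Ce^{2\delta|t|},\qquad\dist(p,\{\sigma_+,\sigma_-\})\leq Ce^{-(1-\delta)|t|}.
\]
So $f$ and $f^{-1}$ are H\"older with exponent $1-2\delta/(1-\delta)$, which exceeds $\nu$ for small $\delta$.

\emph{The statement on bi-Lipschitz maps fails for $d=2$.} Let $X$ be a field on $S^2$ with a hyperbolic periodic orbit $\gamma$ of period $T$; this is an open condition. Let $f$ be the identity on one side of $\gamma$ and $X_T$ on the other. Then $f$ is bi-Lipschitz and commutes with the flow. Its time function jumps by $T$ across $\gamma$, so $f$ is not inner.

\begin{thebibliography}{BCW09}

\bibitem[BCW09]{BCW} C. Bonatti, S. Crovisier and A. Wilkinson, \emph{The $C^1$ generic diffeomorphism has trivial centralizer}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{109} (2009), 185--244.

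\bibitem[BFH21]{BFH} L. Bakker, T. Fisher and B. Hasselblatt, \emph{Centralizers of hyperbolic and kinematic-expansive flows}, Math. Res. Rep. \textbf{2} (2021), 21--44.

\bibitem[BFP20]{BFP} T. Barthelm\'e, S. Fenley and R. Potrie, \emph{Collapsed Anosov flows and self orbit equivalences}, arXiv:2008.06547.

\bibitem[Hur86]{Hurley} M. Hurley, \emph{On the generic nonexistence of first integrals}, Proc. Amer. Math. Soc. \textbf{98} (1986), 142--144.

\bibitem[LOS21]{LOS} M. Leguil, D. Obata and B. Santiago, \emph{On the centralizer of vector fields: criteria of triviality and genericity results}, Math. Z. \textbf{297} (2021), 283--337; arXiv:1810.05085.

\bibitem[Mak03]{Mak} S. Maksymenko, \emph{Smooth shifts along trajectories of flows}, Topology Appl. \textbf{130} (2003), 183--204.

\bibitem[Oba19]{Obata} D. Obata, \emph{Symmetries of vector fields: the diffeomorphism centralizer}, arXiv:1903.05883.

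\bibitem[PdM82]{PdM} J. Palis and W. de Melo, \emph{Geometric theory of dynamical systems}, Springer, 1982.

\bibitem[Pug67]{Pugh} C. Pugh, \emph{An improved closing lemma and a general density theorem}, Amer. J. Math. \textbf{89} (1967), 1010--1021.

\bibitem[Sad79]{Sad} P. Sad, \emph{Centralizers of vector fields}, Topology \textbf{18} (1979), 97--104.

\bibitem[Sma98]{Smale} S. Smale, \emph{Mathematical problems for the next century}, Math. Intelligencer \textbf{20} (1998), 7--15.

\bibitem[Tog78]{Togawa} Y. Togawa, \emph{Centralizers of $C^1$-diffeomorphisms}, Proc. Amer. Math. Soc. \textbf{71} (1978), 289--293.

\end{thebibliography}

\end{document}
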